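\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{const}[thm]{Construction}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\ehk}{e_{\mathrm{HK}}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ann}{ann}

\title{Transcendental Hilbert--Kunz multiplicities in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

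\begin{document}

\begin{abstract}
We show that Hilbert--Kunz multiplicities of two-dimensional local rings need not be rational. In every positive characteristic we construct a primary ideal of a normal surface singularity $Z^d=f(x,y)$, and also a two-dimensional complete local domain, whose Hilbert--Kunz multiplicity is transcendental. Two is the least dimension in which this can happen. We compute the multiplicity in stages, alternating Frobenius with duality on the plane curve $f=0$. We then design the curve so that the stages at which a genericity condition fails are the zeros of a linear recurrence over $\FF_p(t)$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Singularities in characteristic $p$ are often measured by the growth of Frobenius powers. Let $(R,\fm)$ be a Noetherian local ring of characteristic $p$ and let $\fa$ be an $\fm$-primary ideal. For $q$ a power of $p$, write $\fa^{[q]}$ for the ideal generated by the $q$th powers of the elements of $\fa$. Following work of Kunz \cite{Kunz}, Monsky \cite{Monsky} proved the existence of the \emph{Hilbert--Kunz multiplicity}
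\[ \ehk(\fa)=\lim_{q\to\infty}\frac{\ell(R/\fa^{[q]})}{q^{\dim R}}, \]
and raised the question of its rationality. One writes $\ehk(R)=\ehk(\fm)$.

In dimension at most one this number is an integer \cite{Monsky}. Brenner \cite{BrennerIrr} found the first irrational multiplicities, and further examples have recently been obtained from abelian surfaces \cite{Abelian}. These constructions start from cones over projective surfaces, which already have dimension three. Monsky \cite{MonskyTr} had earlier deduced the existence of transcendental multiplicities in high dimension from a conjecture. In this paper we settle the remaining dimension.

\subsection{Multiplicities of surface singularities}

The known results in dimension two point towards rationality. Brenner \cite{BrennerRat} and Trivedi \cite{Trivedi} proved it for homogeneous ideals of standard graded rings, using the Harder--Narasimhan filtrations of Frobenius pullbacks of a syzygy bundle. Without a grading, the $p$-fractals of Monsky and Teixeira \cite{MT1,MT2} give rationality for the surfaces $Z^d=f(x,y)$ over a finite field. To our knowledge, no irrational multiplicity in dimension two has been found before. Our first main result gives one, on a surface of exactly this form.

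\begin{thm}\label{main1}
Let $p$ be a prime and let $k$ be an algebraically closed field of characteristic $p$ which is not algebraic over $\FF_p$. Then the following statements hold.
\begin{enumerate}
\item There is a normal surface singularity $R=k[[x,y,Z]]/(Z^d-f(x,y))$, where $f$ is a polynomial over a finite field, and an $\fm$-primary ideal $\fa\subset R$ such that $\ehk(\fa)$ is transcendental.
\item There is a two-dimensional complete local domain $S$ with residue field $k$ such that $\ehk(S)$ is transcendental.
\end{enumerate}
\end{thm}

\subsection{Computing the multiplicity in stages}

We use two operations on the fractional ideals of the curve $f=0$: Frobenius powers and duality. This reduction is due to Monsky and Teixeira \cite{MT1}, whose `magnifications' and `reflections' include these operations. Alternating the two gives a sequence of fractional ideals, and the multiplicity is a weighted sum of their colengths. Over a finite field there are finitely many ideal classes, so the sequence of classes is eventually periodic.

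Over a larger field we encode each stage by a subspace of $k^n$. A stage contributes a predictable amount unless a certain determinant vanishes. We take the subspaces to be spaces of sections on a singular curve. Passing from stage to stage then becomes a translation on a torus, and the determinants become values of a trinomial theta function. This is modelled on the linearisation of discrete integrable systems on Jacobians of spectral curves, as in Moser and Veselov \cite{MV}. Up to roots of unity, the values we arrange are the terms of Lech's recurrence $t^j+(1-t)^j-1$, which vanishes precisely when $j$ is a power of $p$ \cite{Lech,Derksen}.

The main difficulty is to keep control after a determinant has vanished, since the resulting defect is multiplied by every later Frobenius. We deform $f$ away from a quasi-homogeneous polynomial so that the defect is cancelled exactly at the following stage. The two exceptional stages together make a non-zero contribution, after which the sequence resumes. This leads to our second main result.

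\begin{thm}\label{main2}
For $k$ as above, there are a ring $R$ and an ideal $\fa$ of the form described in Theorem \ref{main1}(1) such that
\[ \ehk(\fa)=r_0+r_1\sum_{e\in\cE}Q^{-2e},\qquad \cE=\{e\geq0 : N\mid e \text{ and } j_0+2e \text{ is a power of } p\}. \]
Here $r_0,r_1\in\QQ$ with $r_1>0$, the integers $Q,j_0>1$ are powers of $p$, and $N$ is odd and prime to $p$.
\end{thm}

\subsection{Applications}

It follows that the Hilbert--Kunz series of a surface singularity need not be an algebraic function, and that the $p$-fractal theorem of \cite{MT1} fails over infinite fields. As in Brenner and Monsky's counterexample to the localisation of tight closure \cite{BM}, a transcendental parameter plays an essential role.

\subsection{Overview of the paper}

In \S\ref{sec:curves} we express the multiplicity in terms of fractional ideals, and in \S\ref{sec:frames} we translate this into linear algebra over $k[[x]]$. The example is defined in \S\ref{sec:def}, which ends with a roadmap of the proof. The proof occupies \S\ref{sec:proof}. We deduce Theorem \ref{main1} and its consequences in \S\ref{sec:app}.

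\subsection*{Notation and Conventions}

The field $k$ is as in Theorem \ref{main1}. We let $\FF\subset k$ be the algebraic closure of $\FF_p$ and fix $t\in k\setminus\FF$. We put $\cO=k[[x]]$, $K=k((x))$ and $A=k[[x,y]]$. The spaces $k^n$, $\cO^n$ and $K^n$ are rings under coordinatewise multiplication. They carry the pairing $(a,b)=\sum a_ib_i$, for which multiplication operators are self-adjoint. A bar denotes reduction modulo $x$. A submodule of $\cO^n$ is \emph{saturated} if it is a direct summand. For $\cO$-lattices $L,L'\subset K^n$ of rank $n$ we write $[L:L']=\ell(L/L\cap L')-\ell(L'/L\cap L')$.

\section{Hilbert--Kunz multiplicities and plane curves}\label{sec:curves}

The material in this section is a version of the method of \cite{MT1}. We include proofs, as we need an exact formula over an infinite field.

\subsection{Fractional ideals}

Let $y_1,\dots,y_n\in x\cO$ be distinct, and put $f=\prod(y-y_i)$ and $B=A/(f)$. We identify $y$ with $(y_1,\dots,y_n)$, so that $B=\cO[y]\subset K^n$. A \emph{fractional ideal} is a $B$-stable $\cO$-lattice $I\subset K^n$ of rank $n$. We set
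\[ \chi(I)=[B:I],\qquad I^*=\{a: aI\subset B\},\qquad I^\vee=\{a:(a,I)\subset\cO\}, \]
and let $I^{[q]}$ be the $B$-module generated by the $q$th powers of the elements of $I$. Euler's formula $B^\vee=f_y^{-1}B$, where $f_y=\partial f/\partial y$, gives
\begin{equation}\label{eq:euler}
I^*=f_yI^\vee,\qquad I^{**}=I,\qquad \chi(I^*)=-\chi(I).
\end{equation}

\begin{lemma}\label{lem:colon}
Let $J\subset A$ be an ideal of finite colength and $q$ a power of $p$. Put $I=JB$ and $I'=(J^{[q]}:f^{q-1})B$. Then $(I')^*=(I^*)^{[q]}$.
\end{lemma}
\begin{proof}
Replacing $J$ by $J+(f)$ changes neither $I$ nor $I'$, so assume $f\in J$. Let $E=H^2_{(x,y)}(A)$, and let $F$ be the action of the $q$th power map on $E$. The sequence $0\to A\xrightarrow{f}A\to B\to0$ identifies $K^n/B=H^1_{(x,y)}(B)$ with $\ann_E f$. Under this identification, the $q$th power map of $K^n/B$ is $f^{q-1}F$.

By flatness of Frobenius, $\ann_EJ^{[q]}$ is generated by $F(\ann_EJ)$. By Matlis duality,
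\[ \ann_E(J^{[q]}:f^{q-1})=f^{q-1}\ann_EJ^{[q]}. \]
Now $\ann_EJ=I^*/B$, and the left hand side is $(I')^*/B$. Thus $(I')^*=(I^*)^{[q]}+B$, which equals $(I^*)^{[q]}$ because $1\in I^*$.
\end{proof}

\subsection{Cyclic covers}\label{sec:cyclic}

Let $(q_j)_{j\geq1}$ be a sequence of powers of $p$ with $q_j>1$ and $q_{j+4}=q_j$. Put
\[ Q_j=q_1\cdots q_j,\qquad Q=Q_4,\qquad d=Q-1,\qquad c=\frac Q{Q_1}-\frac Q{Q_2}+\frac Q{Q_3}-\frac Q{Q_4}. \]
Then $c/d=\sum_{j\geq1}(-1)^{j-1}Q_j^{-1}$. Since $f$ is reduced and $p\nmid d$, the hypersurface $R=A[Z]/(Z^d-f)$ has at most an isolated singularity. Hence it is a normal complete local domain of dimension two.

\begin{prop}\label{prop:series}
Let $J\subset A$ be a proper ideal of finite colength and let $\fa=(J,Z^c)\subset R$. Define $M_1=(JB)^{[q_1]}$ and $M_{j+1}=(M_j^*)^{[q_{j+1}]}$. Then
\[ \ehk(\fa)=d\sum_{j\geq1}\frac{\chi(M_j)}{Q_j^2}. \]
\end{prop}
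\begin{proof}
Put $Q_0=1$ and $n_0=0$. Define $n_j=q_jn_{j-1}$ for $j$ odd, and $n_j=q_jn_{j-1}+q_j-1$ for $j$ even. Let
\[ I_j=(J^{[Q_j]}:f^{n_j})B,\qquad L_j(a)=\ell\big(A/(J^{[Q_j]},f^a)\big). \]
Frobenius powers commute with colons in $A$. So $I_j=I_{j-1}^{[q_j]}$ for $j$ odd, and by Lemma \ref{lem:colon} we have $I_j^*=(I_{j-1}^*)^{[q_j]}$ for $j$ even. Thus $M_j$ is $I_j$ for $j$ odd and $I_j^*$ for $j$ even.

We have $L_j(q_ja)=q_j^2L_{j-1}(a)$ and $L_j(n_j+1)-L_j(n_j)=\chi(I_j)$. Put $n_j'=n_j+1$ for $j$ odd and $n_j'=n_j$ for $j$ even. Induction on $j$ gives
\[ \frac{n_j'}{Q_j}=\sum_{i\leq j}\frac{(-1)^{i-1}}{Q_i},\qquad \frac{L_j(n_j')}{Q_j^2}=\sum_{i\leq j}\frac{\chi(M_i)}{Q_i^2}. \]
In particular $|n_j'-cQ_j/d|\leq1$. On the other hand, the decomposition $R=\bigoplus_{i<d}AZ^i$ gives
\[ \ell(R/\fa^{[Q_j]})=\sum_{i=0}^{d-1}L_j\big(\lceil (cQ_j-i)/d\rceil\big). \]
Finally $0\leq L_j(a+1)-L_j(a)\leq\ell(B/J^{[Q_j]}B)=O(Q_j)$ for all $a$. So $\ell(R/\fa^{[Q_j]})=dL_j(n_j')+O(Q_j)$, and the formula follows.
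\end{proof}

\section{The multiplicity in stages}\label{sec:frames}

From now on $n=3r$.

\subsection{Cyclic subspaces and frames}

Let $w\in k^n$. An $r$-dimensional subspace $W\subset k^n$ is \emph{$w$-cyclic} if $W+wW+w^2W=k^n$. In this case we put $W^\dagger=(W+wW)^\perp$. The pairings between the spaces $w^iW$ and $w^jW^\dagger$, for $0\leq i,j\leq2$, vanish if $i+j<2$ and are perfect if $i+j=2$. Hence $W^\dagger$ is $w$-cyclic and $W^{\dagger\dagger}=W$.

\begin{defn}
Let $z\in\cO^n$. A \emph{$z$-frame} is a free $\cO$-submodule $\Lambda\subset K^n$ of rank $r$ such that $\Lambda+z\Lambda+z^2\Lambda$ has rank $n$.
\begin{enumerate}
\item Its \emph{defect} is $\delta(\Lambda)=[\cO^n:\Lambda+z\Lambda+z^2\Lambda]$.
\item Its \emph{dual} is the $z$-frame $\Lambda^\dagger=\{a\in K^n:(a,\Lambda+z\Lambda)=0,\ (a,z^2\Lambda)\subset\cO\}$.
\item It is \emph{$m$-bounded} if $z^3\Lambda\subset x^{-m}(\Lambda+z\Lambda+z^2\Lambda)$.
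\end{enumerate}
For an $\cO$-submodule $\Lambda\subset K^n$, we write $\Lambda(x^q)$ for the $\cO$-span of its image under the $k$-linear substitution $x\mapsto x^q$.
\end{defn}

\begin{rmk}\label{rmk:regular}
Suppose that $\Lambda\subset\cO^n$ is saturated and $\bar\Lambda$ is $\bar z$-cyclic. By Nakayama's lemma, $\Lambda$ is a $0$-bounded frame of defect $0$, and $\Lambda^\dagger$ is saturated with reduction $\bar\Lambda^\dagger$.
\end{rmk}

\begin{lemma}\label{lem:dual}
Suppose that $z$ has distinct entries, and let $y=x^mz$ with $m\geq1$. If $\Lambda$ is an $m$-bounded $z$-frame, then
\[ [\cO^n:B\Lambda]=\delta(\Lambda)+3mr\qquad\text{and}\qquad (B\Lambda)^\vee=x^{-2m}B\Lambda^\dagger. \]
\end{lemma}
\begin{proof}
We have $y^3\Lambda\subset x^{2m}(\Lambda+z\Lambda+z^2\Lambda)\subset\Lambda+y\Lambda+y^2\Lambda$. So $B\Lambda=\Lambda\oplus y\Lambda\oplus y^2\Lambda$, which gives the index.

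The module $\Lambda'=x^{-2m}\Lambda^\dagger$ is orthogonal to $\Lambda+y\Lambda$ and pairs perfectly with $y^2\Lambda$. So it lies in the $B$-module $(B\Lambda)^\vee$. The pairing of $\Lambda'+y\Lambda'+y^2\Lambda'$ with $B\Lambda$ is therefore $\cO$-valued. It is block anti-triangular with invertible anti-diagonal blocks, and hence perfect.
\end{proof}

\subsection{The contribution of the defects}

For $q$ a power of $p$, let $\psi_q$ be the automorphism of $K^n$ which raises every coefficient to the $q$th power and fixes $x$. Let $(q_j)$ be as in \S\ref{sec:cyclic}.

\begin{thm}\label{thm:stages}
Let $z\in\cO^n$ have distinct entries and put $z^{(j)}=\psi_{Q_j}^{-1}(z)$. Let $m\geq1$, and suppose that for each $j\geq1$ we are given an $m$-bounded $z^{(j)}$-frame $\Lambda_j$, of defect $\delta_j$, such that
\[ \Lambda_1=V\otimes\cO \ \text{ for a subspace } V\subset k^n,\qquad \Lambda_{j+1}=\Lambda_j^\dagger(x^{q_{j+1}}). \]
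Let $f=\prod(y-x^mz_i)$. Then $R=A[Z]/(Z^d-f)$ has an $\fm$-primary ideal $\fa$ with
\[ \ehk(\fa)-d\sum_{j\geq1}\frac{\delta_j}{Q_j^2}\in\QQ. \]
\end{thm}
\begin{proof}
No coordinate vanishes identically on $V$, so $BV$ is a fractional ideal. Choose $b$ so large that $x^bBV$ is a proper ideal of $B$. Let $J\subset A$ be its preimage and take $\fa=(J,Z^c)$.

Each $\hat\Lambda_j=\psi_{Q_j}(\Lambda_j)$ is an $m$-bounded $z$-frame of defect $\delta_j$. Moreover $\hat\Lambda_1$ is spanned by the $q_1$th powers of the elements of $V$, and $\hat\Lambda_{j+1}$ by the $q_{j+1}$th powers of the elements of $\hat\Lambda_j^\dagger$. By \eqref{eq:euler} and Lemma \ref{lem:dual}, the ideals of Proposition \ref{prop:series} are
\[ M_j=\gamma_jB\hat\Lambda_j,\qquad \gamma_1=x^{bq_1},\qquad \gamma_{j+1}=(x^{-2m}f_y/\gamma_j)^{q_{j+1}}. \]
Let $D_j$ be the sum of the orders of the entries of $\gamma_j$. Then $\chi(M_j)=\delta_j+D_j+C$ and $D_{j+1}=q_{j+1}(C'-D_j)$, for integers $C,C'$ independent of $j$. Hence $D_{j+4}-QD_j$ has period four. So for fixed $j$, the sequence $(D_{j+4e})_e$ is a rational linear combination of $1$ and $Q^e$. As $Q_{j+4e}=Q^eQ_j$, the series $\sum(D_j+C)Q_j^{-2}$ converges to a rational number.
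\end{proof}

\section{A sequence with sparse defects: Definitions and Results}\label{sec:def}

We now construct data as in Theorem \ref{thm:stages}, with $r=30$ and $n=90$.

\subsection{The choice of constants}

For a power $q>2$ of $p$, the group $G(q)=\{\sigma\in\FF^*:\sigma^q=\sigma^2\}$ has odd order, and this order tends to infinity with $q$. If $q''$ is a power of $p$ congruent to $1$ modulo $|G(q)|$, then $G(q)\subset G(qq'')$. So there is an infinite group $G\subset\FF^*$ which is an increasing union of groups $G(q)$. We fix such a $G$, and distinct elements $\lambda,\lambda'\in G\setminus\{1\}$.

\begin{defn}
For polynomials $\alpha,\beta\in k[s]$ of degree at most $4$, put
\[ \pi=s^3\beta-\alpha,\qquad \mu=\alpha\beta\pi. \]
The pair $(\alpha,\beta)$ is \emph{admissible} if $\mu$ has $15$ distinct non-zero roots and $\pi(1)\neq0$. In that case we let $\iota$ be the ratio of the leading coefficients of $\beta$ and $\alpha$, and we put $\iota'=\alpha(0)/\beta(0)$.
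\end{defn}

Let $\cP$ be the $8$-dimensional $\FF$-vector space of pairs with $\alpha(s)=s\beta(s)$ at $s=\lambda$ and $s=\lambda'$.

\begin{lemma}\label{lem:pairs}
There are two admissible pairs in $\cP$ for which all roots of $\pi$ lie in $G$, and on which $\lambda^3\lambda'\iota-\iota'$ takes different values.
\end{lemma}
\begin{proof}
If $\pi=0$ for a pair in $\cP$, then $\beta$ has degree at most one and vanishes at $\lambda$ and $\lambda'$, so the pair is zero. Thus $(\alpha,\beta)\mapsto\pi$ maps $\cP$ isomorphically onto the polynomials of degree at most $7$. As $G$ is infinite, the pairs for which all roots of $\pi$ lie in $G$ are Zariski dense.

Each of $\alpha$ and $\beta$ can also be prescribed arbitrarily. If $\beta(\lambda)\beta(\lambda')\neq0$, then a general $\alpha$ with the required two values is prime to $\beta$. If moreover $\alpha(0)\neq0$, then $\pi$ is prime to both. So admissibility is a non-empty open condition. Finally, the four extreme coefficients of $\alpha$ and $\beta$ are independent linear forms on $\cP$, so $\lambda^3\lambda'\iota-\iota'$ is not constant.
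\end{proof}

\begin{const}\label{const:pairs}
We choose six admissible pairs $(\alpha_l,\beta_l)$, and attach the index $l$ to the associated $\pi,\mu,\iota,\iota'$.

For $l=3,4,6$ take the first pair of Lemma \ref{lem:pairs}, and for $l=5$ take the second. Choose a finite field $\FF_{q'}$ containing the roots of $\pi_3$ and $\pi_5$, and choose $\varpi\in G\setminus\FF_{q'}$. For $l=1,2$ put
\[ \alpha_l(s)=\varpi^3\alpha_3(s/\varpi)+\nu_ls^3,\qquad \beta_l(s)=\beta_3(s/\varpi)+\nu_l, \]
where the elements $\nu_l\in k\setminus\FF$ will be specified in \S\ref{sec:theta}. Then $\pi_l=\varpi^3\pi_3(s/\varpi)$ does not depend on $\nu_l$, and its roots lie in $G\setminus\FF_{q'}$. These pairs are admissible for $\nu_l=0$, and therefore for $\nu_l$ transcendental over $\FF$.

Put $\omega=\varpi^{4(q'-1)}$. This is a root of unity of odd order $N>1$. Finally, fix a power $q>2$ of $p$ such that $G(q)$ contains $\lambda$ and the roots of all the $\pi_l$.
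\end{const}

\subsection{A singular curve and three pencils}

Let $D_1,\dots,D_6$ be copies of $\PP^1$ with coordinate $s$. The \emph{marked points} are the roots of $\mu_l$ on $D_l$. There are $90$ of them, and they index the coordinates of $k^n$.

A \emph{form of weight $i$} is a tuple $F=(F_l)$ of six polynomials of degree at most $5i$, viewed as a section of $\cO_{\PP^1}(5i)$ on each $D_l$. The value of $F_l$ at $\infty$ means its coefficient of $s^{5i}$. We write $\ev F\in k^n$ for the vector of values at the marked points. We define forms of weight one by
\[ (a_1,b_1)=(s\alpha,\beta),\qquad (a_2,b_2)=(\alpha,s\beta),\qquad (a_3,b_3)=\begin{cases}(\omega a_1,b_1)&\text{on } D_1,D_2,\\ (a_1,b_1)&\text{otherwise,}\end{cases} \]
and $g_j=a_j-b_j$. The forms $a_j$ and $b_j$ have no common zero, and
\begin{equation}\label{eq:mu}
\mu=a_1b_2^2-b_1a_2^2.
\end{equation}

The three ratios $a_j/b_j$ are all $0$ at the roots of $\alpha$, and all $\infty$ at the roots of $\beta$. At a root $\sigma$ of $\pi$ they are $\sigma^4$, $\sigma^2$ and $\sigma^{4q'}$ respectively. None of these values is $1$, so $g_j$ vanishes at no marked point. The vectors $w_j=\ev b_j/\ev g_j$ lie in $\FF^n$ and satisfy
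\begin{equation}\label{eq:w}
w_1=w_2^q,\qquad w_3=w_1^{q'},\qquad w_2^2=(2w_2+1)w_1.
\end{equation}

We join the six lines at five \emph{junctions}. Writing $(l,s)$ for the point $s\in D_l$, these are
\begin{gather*}
P_0=\{(1,0),(2,0),(3,0)\},\qquad P_\infty=\{(1,\infty),(2,\infty),(6,\infty)\},\\
P_1=\{(3,\lambda),(4,\lambda)\},\qquad P_2=\{(4,\lambda'),(5,\lambda')\},\qquad P_3=\{(5,\lambda),(6,\lambda)\}.
\end{gather*}
We call these twelve points the \emph{ends}. There are three paths from $P_0$ to $P_\infty$, namely $D_1$, $D_2$ and the chain $D_3,D_4,D_5,D_6$. At an end of $P_1$, $P_2$ or $P_3$ we have
\begin{equation}\label{eq:ends}
\alpha=s\beta\neq0,\qquad \pi=(s^3-s)\beta\neq0,\qquad a_1=s^2b_1,\qquad g_2=0.
\end{equation}

\begin{defn}
A \emph{gluing datum} is a function $v$ from the ends to $k^*$. We let $S_i(v)$ be the space of forms $F$ of weight $i$ such that $F/v$ is constant on each of $P_0,P_1,P_2,P_3$ and has sum zero over $P_\infty$. We put
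\[ X_1(v)=\frac{v(1,0)}{v(1,\infty)},\qquad X_2(v)=\frac{v(2,0)}{v(2,\infty)},\qquad X_3(v)=\frac{v(3,0)\,v(4,\lambda)\,v(5,\lambda')\,v(6,\lambda)}{v(3,\lambda)\,v(4,\lambda')\,v(5,\lambda)\,v(6,\infty)}, \]
and define the \emph{theta function} $\theta(v)=X_1(v)+X_2(v)+X_3(v)$.
\end{defn}

For $i\geq1$ the six linear conditions are independent, so $\dim S_i(v)=30i$. Propagating constants along the three paths shows that $S_0(v)=0$ if $\theta(v)\neq0$. If $\theta(v)=0$, then $S_0(v)$ is spanned by a tuple of six non-zero constants.

For $j=1,3$, let $h_j$ be the gluing datum given by the values of $a_j$ on $P_\infty$ and of $b_j$ on the other junctions. Let $h_2$ be given by $b_2$ on $P_\infty$ and by $a_2$ on the other junctions. Then $(a_j/h_j,b_j/h_j)$ is a constant non-zero vector on each junction. So multiplication by $a_j$ or $b_j$ maps $S_i(v)$ to $S_{i+1}(vh_j)$. We put
\[ H=h_1h_2^2,\qquad \Delta=h_1/h_2,\qquad \kappa=h_3/h_1. \]
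By \eqref{eq:mu}, the function $\mu/H$ is a non-zero constant on each junction.

\subsection{The values of the theta function}\label{sec:theta}

We have $X_3(\Delta)\in\FF^*$, and $X_l(\Delta)=\iota_l/\iota_l'$ for $l=1,2$. The latter is a non-constant affine function of $\nu_l$ with coefficients in $\FF$. We complete Construction \ref{const:pairs} by choosing $\nu_1,\nu_2$ so that
\[ X_1(\Delta)=tX_3(\Delta),\qquad X_2(\Delta)=(1-t)X_3(\Delta). \]
Also $X_1(\kappa)=X_2(\kappa)=\omega^{-1}$ and $X_3(\kappa)=1$. Fix a gluing datum $v_*$ with $(X_1,X_2,X_3)=(1,1,-1)$. Then
\[ \theta(v_*\Delta^j\kappa^i)=X_3(\Delta)^j\big(\omega^{-i}(t^j+(1-t)^j)-1\big). \]
For $j\geq1$ we claim that
\begin{equation}\label{eq:lech}
\theta(v_*\Delta^j\kappa^i)=0\iff N\mid i\ \text{ and $j$ is a power of $p$.}
\end{equation}
Indeed, vanishing is a polynomial identity in $t$, and its constant term gives $\omega^i=1$. After extracting $p$th roots we may assume $p\nmid j$, and then the linear term gives $j=1$. The converse is clear.

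Choose a power $j_0\geq4$ of $p$ such that $j_0-2$ is not congruent modulo $N$ to any power of $p$. This is possible: otherwise the residues of the powers of $p$ would be stable under subtracting $2$, and so would include $0$. For $e\geq0$ put
\[ \Theta_e=v_*\Delta^{j_0+2e}\kappa^e, \]
and let $\cE$ be the set defined in Theorem \ref{main2}.

\begin{lemma}\label{lem:theta}
We have $\theta(\Theta_e)=0$ if and only if $e\in\cE$. For every $e\geq0$, the function $\theta$ is non-zero on each of
\[ \Theta_e\Delta^{-2},\quad \Theta_e\kappa,\quad \Theta_e\Delta^{-1},\quad \Theta_e\Delta^{-1}\kappa^{-1},\quad \Theta_e\Delta\kappa,\quad \Theta_e\Delta\kappa^2. \]
\end{lemma}
\begin{proof}
The first statement is \eqref{eq:lech}. Vanishing on either of the first two data would give a power of $p$ congruent to $j_0-2$ modulo $N$. In the other four, the exponent of $\Delta$ is at least $3$ and its parity differs from that of $p$, so it is not a power of $p$.
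\end{proof}

\subsection{The sequence of frames}

Let $\eps\in k^n$ be the idempotent which is $1$ on the marked points of $D_4\cup D_5$ and $0$ on the others. For a form $F$, we write $\eps F$ for the form which equals $F$ on $D_4\cup D_5$ and zero elsewhere. Put
\[ \zeta=1/(\lambda^2-1). \]
This is the value of $b_1/g_1$ on $P_1$ and $P_3$. Note that $\zeta^q=1/(\lambda^4-1)\neq\zeta$.

\begin{const}\label{const:frames}
Choose $\eta\in\FF^n$ with distinct entries, and a finite field $\FF_0$ containing $\zeta$ and the entries of $w_2$ and $\eta$. Put $q_2=q$ and $q_4=qq'$. Choose powers $q_1,q_3>1$ of $p$ such that $q_1q_2$ and $q_3q_4$ are powers of $|\FF_0|$, and extend $(q_j)$ with period four. Let
\[ z=w_2+x\,\eps\,(w_2-\zeta)+x^{q+1}\eta. \]
The entries of $z$ are distinct. By \eqref{eq:w}, the twists $z^{(j)}=\psi_{Q_j}^{-1}(z)$ have period four, and
\begin{equation}\label{eq:twists}
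z^{(1)}\equiv w_1+x\eps(w_1-\zeta^q)\bmod x^2,\qquad z^{(2)}=z^{(4)}=z,\qquad z^{(3)}\equiv w_3\bmod x.
\end{equation}
We put $\Lambda_1=\ev S_1(\Theta_0h_2^2/h_1)\otimes\cO$. As long as $\Lambda_j$ is a $z^{(j)}$-frame, we define $\Lambda_{j+1}=\Lambda_j^\dagger(x^{q_{j+1}})$.
\end{const}

\begin{thm}\label{thm:defects}
For every $j\geq1$, the module $\Lambda_j$ is a $2q$-bounded $z^{(j)}$-frame. Its defect is
\[ \delta_j=\begin{cases}1&\text{if } j=4e+1 \text{ with } e\in\cE,\\ -2q&\text{if } j=4e+2\text{ with } e\in\cE,\\ 0&\text{otherwise.}\end{cases} \]
\end{thm}

\subsection{Roadmap of the proof}

A subspace of $k^n$ has \emph{type $v$} if it equals $\gamma\ev S_1(v)$ for some $\gamma\in(k^*)^n$. We prove by induction on $e$ that
\begin{equation}\label{eq:ind}
\Lambda_{4e+1}\text{ is saturated, and its reduction has type }\Theta_eh_2^2/h_1.
\end{equation}
In \S\ref{sec:regular} we treat the stages at which no theta value vanishes. For $e\in\cE$ this leaves stages $4e+1$ and $4e+2$. In \S\ref{sec:first} we show that the first of these has defect exactly one, so that its dual acquires a simple pole. At the next stage this becomes a pole of order $q$. In \S\ref{sec:second} we show that it is cancelled by a zero of order exactly $q$, so that the dual is saturated again. We assemble these results in \S\ref{sec:end}.

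\section{A sequence with sparse defects: Proof of the Main Theorem}\label{sec:proof}

\subsection{The regular stages}\label{sec:regular}

\begin{lemma}\label{lem:pencil}
Let $v$ be a gluing datum and let $j\in\{1,2,3\}$.
\begin{enumerate}
\item If $\theta(v/h_j)\neq0$, then $S_2(vh_j)=g_jS_1(v)\oplus b_jS_1(v)$.
\item We always have $S_3(vh_j)=g_jS_2(v)+b_jS_2(v)$.
\item The map $\ev$ is injective on forms of weight at most two. Its kernel on $S_3(v)$ is $\mu S_0(v/H)$.
\item If $\theta(v/h_j)\neq0$ and $\theta(vh_j^2/H)\neq0$, then $W=\gamma\ev S_1(v)$ is $w_j$-cyclic for every $\gamma\in(k^*)^n$, and
\[ W+w_jW=\gamma(\ev g_j)^{-1}\ev S_2(vh_j). \]
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $g_jF=b_jF'$ with $F,F'\in S_i(v)$. As $g_j$ and $b_j$ have no common zero, $F=b_jE$ and $F'=g_jE$ for a form $E$ of weight $i-1$. On each junction one of $g_j/h_j$ and $b_j/h_j$ is a non-zero constant, so $E\in S_{i-1}(v/h_j)$. Now (1) and (2) follow by counting dimensions. A form which vanishes at the marked points is divisible by $\mu$, and this gives (3). Statement (4) follows from the first three.
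\end{proof}

\begin{prop}\label{prop:regular}
Let $e\geq0$ and write $\Theta=\Theta_e$.
\begin{enumerate}
\item Suppose that $e\notin\cE$ and \eqref{eq:ind} holds. Then $\Lambda_{4e+1}$ and $\Lambda_{4e+2}$ are $0$-bounded frames of defect $0$, and $\Lambda_{4e+3}$ is saturated with reduction of type $\Theta h_2$.
\item Suppose that $\Lambda_{4e+3}$ is saturated with reduction of type $\Theta h_2$. Then $\Lambda_{4e+3}$ and $\Lambda_{4e+4}$ are $0$-bounded frames of defect $0$, and \eqref{eq:ind} holds for $e+1$.
\end{enumerate}
\end{prop}
\begin{proof}
We apply Lemma \ref{lem:pencil}(4) to the following four cases.
\[
\begin{array}{c|c|c|c|c}
v& j& v/h_j& vh_j^2/H& vh_j\\ \hline
\Theta h_2^2/h_1&1&\Theta\Delta^{-2}&\Theta&\Theta h_2^2\\
\Theta h_2&2&\Theta&\Theta\Delta^{-1}&\Theta h_2^2\\
\Theta h_2&3&\Theta\Delta^{-1}\kappa^{-1}&\Theta\Delta\kappa^2&\Theta h_2h_3\\
\Theta h_3&2&\Theta\Delta\kappa&\Theta\kappa&\Theta h_2h_3
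\end{array}
\]
By Lemma \ref{lem:theta}, its hypotheses hold in the last two rows, and also in the first two if $e\notin\cE$.

For (1), the reduction $W$ of $\Lambda_{4e+1}$ is $w_1$-cyclic by the first row. By the second row there is a $w_2$-cyclic subspace $W'$ of type $\Theta h_2$ with $W'+w_2W'=W+w_1W$. So the $w_1$-dual of $W$ is the $w_2$-dual of $W'$. It is therefore $w_2$-cyclic, with $w_2$-dual $W'$. We conclude by applying Remark \ref{rmk:regular} twice, using \eqref{eq:twists}.

Statement (2) follows in the same way from the last two rows, since $\Theta_eh_3=\Theta_{e+1}h_2^2/h_1$.
\end{proof}

\subsection{The first exceptional stage}\label{sec:first}

In this subsection and the next, we fix $e\in\cE$, assume \eqref{eq:ind}, and write $\Theta=\Theta_e$. Let $E=(E_l)$ span $S_0(\Theta)$. Put $\Lambda=\Lambda_{4e+1}$ and $W=\bar\Lambda$. By construction, $\Lambda$ agrees with $W\otimes\cO$ modulo $x^2$.

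Multiplying a frame by $\gamma\in(k^*)^n$ multiplies its dual by $\gamma^{-1}$, and affects neither its defect nor its boundedness. So we may assume that $W=\ev(g_1^2S_1(\Theta h_2^2/h_1))$. Since $\theta(\Theta\Delta^{-2})\neq0$, Lemma \ref{lem:pencil} gives
\[ U:=W\oplus w_1W=\ev\big(g_1S_2(\Theta h_2^2)\big),\qquad \Pi:=U+w_1U=\ev S_3(\Theta H). \]
The kernel of $\ev$ on $S_3(\Theta H)$ is spanned by $\mu E$, so $\Pi$ is a hyperplane.

For $F\in S_3(\Theta H)$ and $i=1,2,3$, the function $F/\mu E$ takes the same value at the two ends of $P_i$. We denote this value by $F[P_i]$.

\begin{lemma}\label{lem:trunc}
For $F\in S_3(\Theta H)$, we have $\eps\ev F\in\Pi$ if and only if $F[P_1]=F[P_3]$.
\end{lemma}
\begin{proof}
We have $\eps\ev F\in\Pi$ if and only if $\eps F+\tau\mu E\in S_3(\Theta H)$ for some tuple of constants $\tau=(\tau_l)$. The condition at $P_0$ says that $\tau_1=\tau_2=\tau_3$. The form $\mu E$ satisfies the condition at $P_\infty$ with three non-zero terms, so that condition then says that $\tau_6=\tau_1$. The remaining three conditions are
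\[ \tau_3=\tau_4+F[P_1],\qquad \tau_4=\tau_5,\qquad \tau_5+F[P_3]=\tau_6. \]
This system is soluble precisely when $F[P_1]=F[P_3]$.
\end{proof}

\begin{prop}\label{prop:first}
The module $\Lambda$ is a $1$-bounded $z^{(1)}$-frame of defect $1$.
\end{prop}
\begin{proof}
In this proof we write $a,b,g$ for $a_1,b_1,g_1$. By Lemma \ref{lem:pencil} and a dimension count, there are unique $F_i,G_i\in S_1(\Theta h_2^2/h_1)$ with
\begin{equation}\label{eq:quad}
\mu E=g^2F_0+gbF_1+b^2F_2=a^2G_0+abG_1+b^2G_2.
\end{equation}
The two expressions are related by the substitution $a=g+b$.

Consider the map $\Lambda^3\to\cO^n$ given by multiplication by $1,z^{(1)},(z^{(1)})^2$. Its reduction has image $\Pi$, and kernel spanned by $(\ev(g^2F_i))_i$. Its determinant therefore has order one if and only if its first-order term maps this kernel vector outside $\Pi$. By \eqref{eq:twists}, the image in question is $\eps\ev\Phi$, where
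\[ \Phi=(b-\zeta^qg)(gF_1+2bF_2)=(b-\zeta^qg)\big((2aG_0+bG_1)+(aG_1+2bG_2)\big). \]
By Lemma \ref{lem:trunc}, we must show that $\Phi[P_1]\neq\Phi[P_3]$.

Put $\rho_0=a^2G_0/\mu E$ and $\rho_2=b^2G_2/\mu E$, so that $abG_1/\mu E=1-\rho_0-\rho_2$. On both $P_1$ and $P_3$ we have $a=\lambda^2b$ and $b=\zeta g$, and so
\[ \frac{\Phi}{\mu E}=(\zeta-\zeta^q)\Big(\frac ga(1+\rho_0-\rho_2)+\frac gb(1-\rho_0+\rho_2)\Big) \]
there. As $\zeta\neq\zeta^q$ and $g/a\neq g/b$, it suffices to show that $\rho_0-\rho_2$ takes different values on $P_1$ and $P_3$.

On $D_l$, equation \eqref{eq:quad} reads
\[ s^2\alpha^2G_0+s\alpha\beta G_1+\beta^2G_2=E_l\,\alpha\beta(s^3\beta-\alpha). \]
Hence $\beta$ divides $G_0$ and $\alpha$ divides $G_2$. Comparing the coefficients of $s^{15}$ and the constant terms gives
\[ G_0=E_l(\iota_ls+c_l)\beta,\qquad G_2=-E_l(\iota_l'+c_l's)\alpha \]
for some constants $c_l,c_l'$. By \eqref{eq:ends}, at the ends of $D_4$ and $D_5$ we obtain
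\[ \rho_0=\frac{s^2(\iota_ls+c_l)}{s^2-1},\qquad \rho_2=-\frac{\iota_l's^{-1}+c_l'}{s^2-1}. \]
Each of $\rho_0$ and $\rho_2$ takes the same value at the two ends of $P_2$. This determines $c_5-c_4$ and $c_5'-c_4'$, and yields
\[ (\rho_0-\rho_2)(5,\lambda)-(\rho_0-\rho_2)(4,\lambda)=\frac{\lambda-\lambda'}{\lambda\lambda'(\lambda^2-1)}\Big(\lambda^3\lambda'(\iota_5-\iota_4)-(\iota_5'-\iota_4')\Big). \]
This is non-zero by Lemma \ref{lem:pairs}. So the defect is one. The image of $\Lambda^3$ then contains $x\cO^n$, which proves $1$-boundedness.
\end{proof}

Let us describe the dual of $\Lambda$. The module $\Lambda+z^{(1)}\Lambda$ is saturated, with reduction $U$. Let $C\subset\cO^n$ be its orthogonal complement, so that $\bar C=U^\perp$. The pairing $(\,\cdot\,,(z^{(1)})^2\,\cdot\,)$ on $C\times\Lambda$ has determinant of order one. Hence
\[ \Lambda^\dagger=C+x^{-1}\cO u, \]
where $u\in C$ is such that $\bar u$ spans $\Pi^\perp$.

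The vector $z^{(1)}u$ pairs with $\Lambda+z^{(1)}\Lambda$ into $x\cO$. So we can write
\begin{equation}\label{eq:phi}
z^{(1)}u=u'+x\phi,\qquad u'\in C,\quad \phi\in\cO^n.
\end{equation}
For $\xi\in\Lambda$ we have $(\phi,\xi)=0$ and $(\phi,z^{(1)}\xi)=x^{-1}(u,(z^{(1)})^2\xi)$. If $\bar\xi$ spans the right kernel of the reduced pairing, then the last quantity is a unit, because the determinant has order exactly one. Thus
\begin{equation}\label{eq:phi2}
(\bar\phi,W)=0,\qquad (\bar\phi,w_1\xi)\neq0\ \text{ whenever } 0\neq\xi\in W \text{ and } w_1^2\xi\in U.
\end{equation}

\subsection{The second exceptional stage}\label{sec:second}

We keep the notation of \S\ref{sec:first}, and put
\[ W'=\ev\big(g_1g_2S_1(\Theta h_2)\big),\qquad \xi_*=\ev(g_1g_2^2E)\in W',\qquad \phi'=\bar\phi-\eps(w_1-\zeta^q)\bar u. \]

\begin{lemma}\label{lem:facts}
The following statements hold.
\begin{enumerate}
\item The space $\bar C+w_2\bar C$ has dimension $60$, and its orthogonal complement is $W'$.
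\item The space $\{\xi\in W':w_2^2\xi\in U\}$ is spanned by $\xi_*$.
\item We have $\eps W'\subset U$ and $\eps(w_1-\zeta)\bar u\in\bar C$.
\item We have $((2w_2+1)\xi_*,\phi')\neq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The orthogonal complement is $\{\xi\in U:w_2\xi\in U\}$, which contains $W'$. Since $\theta(\Theta\Delta^{-1})\neq0$, parts (2) and (3) of Lemma \ref{lem:pencil} give $U+w_2U=k^n$. So the complement has dimension $30$, and equals $W'$.

(2) Let $\xi=\ev(g_1g_2F)\in W'$. By the proof of (1), we have $w_2^2\xi\in U$ if and only if $w_2\xi\in W'$. This says that $b_2F\in g_2S_1(\Theta h_2)$, which is equivalent to $F\in g_2S_0(\Theta)$.

(3) If a form in some $S_i(v)$ vanishes on $P_1$ and $P_3$, then its product with $\eps$ lies in $S_i(v)$. The form $g_2$ vanishes there, so $\eps W'\subset U$. The form $b_1-\zeta g_1$ also vanishes there, so $\eps(w_1-\zeta)U\subset\Pi=\bar u^\perp$. This gives the second claim.

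(4) Put $\xi'=(2w_2+1)\xi_*=\ev(g_1g_2(a_2+b_2)E)\in W'$. By (3) we have $(w_1-\zeta^q)\eps\xi'\in\Pi$, and so $(\xi',\phi')=(\xi',\bar\phi)$. Write $\xi'=\xi_0+w_1\xi_1$ with $\xi_0,\xi_1\in W$. By \eqref{eq:w} we have $w_1\xi'=w_2^2\xi_*\in U$, and so $w_1^2\xi_1\in U$. By \eqref{eq:phi2}, it remains to show that $\xi_1\neq0$.

If $\xi_1=0$, then $g_1$ divides $g_2(a_2+b_2)E=(a_2^2-b_2^2)E$, by injectivity of $\ev$ in weight two. At a zero of $g_1$ we then have $a_1=b_1$ and $a_2^2=b_2^2$, so $\mu$ vanishes there by \eqref{eq:mu}. This is impossible, as $g_1$ vanishes at no marked point.
\end{proof}

\begin{prop}\label{prop:second}
The module $\Lambda_{4e+2}$ is a $2q$-bounded $z$-frame of defect $-2q$. Its dual is saturated, with reduction $W'$.
\end{prop}
\begin{proof}
Let a tilde denote the substitution $x\mapsto x^q$. Thus
\[ \Lambda_{4e+2}=\tilde C+x^{-q}\cO\tilde u, \]
and $\tilde C=C(x^q)$ agrees with $\bar C\otimes\cO$ modulo $x^q$. By Lemma \ref{lem:facts}(1), the module $\tilde C+z\tilde C$ is saturated of rank $60$. Its orthogonal complement $L\subset\cO^n$ is saturated with reduction $W'$. We claim that
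\begin{equation}\label{eq:key}
(\xi,z^2\tilde u)\equiv x^q\big((2w_2+1)\bar\xi,\phi'\big)\bmod x^{q+1}\qquad\text{for all }\xi\in L.
\end{equation}

Put $w=w_2-\zeta$ and $\gamma=1+x\eps$, so that $z-\zeta\equiv\gamma w$ modulo $x^{q+1}$. Since $\eps W'\subset U$ and $wW'\subset U$, the module $\gamma^{-1}(W'\otimes\cO)$ is orthogonal to both $\bar C$ and $\gamma w\bar C$. It is saturated of rank $30$, so it agrees with $L$ modulo $x^q$. In particular
\begin{equation}\label{eq:epsL}
(L,\eps\tilde C)\subset x^q\cO.
\end{equation}

By \eqref{eq:twists} and \eqref{eq:phi} we have $w_1u\equiv u'+x\phi'$ modulo $x^2$. Hence $w_1\tilde u\equiv\tilde u'+x^q\phi'$ modulo $x^{2q}$. The last identity of \eqref{eq:w} can be written as
\[ w^2=(2w_2+1)w_1-2\zeta w-\zeta^2,\qquad\text{where } 2w_2+1=2w+2\zeta+1. \]
Applying it to $\tilde u$ gives
\[ w^2\tilde u\equiv wu_1+u_0+x^q(2w_2+1)\phi'\bmod x^{2q}, \]
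where $u_1=2(\tilde u'-\zeta\tilde u)$ and $u_0=(2\zeta+1)\tilde u'-\zeta^2\tilde u$ lie in $\tilde C$.

Now let $\xi\in L$. As $\xi$ is orthogonal to $\tilde C+z\tilde C$, we have modulo $x^{q+1}$
\begin{align*}
(\xi,z^2\tilde u)&=(\xi,(z-\zeta)^2\tilde u)\equiv(\xi,\gamma^2w^2\tilde u)\\
&\equiv(\xi,(z-\zeta)\gamma u_1)+(\xi,\gamma^2u_0)+x^q\big((2w_2+1)\bar\xi,\phi'\big)\\
&=x\,(\xi,(z-\zeta)\eps u_1)+(2x+x^2)(\xi,\eps u_0)+x^q\big((2w_2+1)\bar\xi,\phi'\big).
\end{align*}
The second term vanishes modulo $x^{q+1}$ by \eqref{eq:epsL}. For the first term, note that $u_1\equiv2(w_1-\zeta)\bar u$ modulo $x^q$. So $\eps u_1\in\tilde C+x^q\cO^n$ by Lemma \ref{lem:facts}(3), and this term also vanishes modulo $x^{q+1}$. This proves \eqref{eq:key}.

By \eqref{eq:key}, the pairing $(\,\cdot\,,z^2\,\cdot\,)$ on $L\times\Lambda_{4e+2}$ is $\cO$-valued. Suppose that $\bar\xi\in W'$ lies in the kernel of its reduction. Pairing with $\tilde C$ shows that $w_2^2\bar\xi\in U$, so $\bar\xi$ is a multiple of $\xi_*$ by Lemma \ref{lem:facts}(2). Pairing with $x^{-q}\tilde u$ then shows that $\bar\xi=0$, by \eqref{eq:key} and Lemma \ref{lem:facts}(4). So the pairing is perfect. This proves that $\Lambda_{4e+2}$ is a frame with dual $L$.

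The module $\Lambda_{4e+2}+z\Lambda_{4e+2}$ contains the saturated module $\tilde C+z\tilde C$ with quotient of length $2q$. By perfectness, $z^2\Lambda_{4e+2}$ and $\cO^n$ have the same image modulo the $K$-span of this module. Hence the defect is $-2q$. Similarly $\tilde C+z\tilde C+z^2\tilde C$ has colength $q$ in $\cO^n$, so it contains $x^q\cO^n$. As $z^3\Lambda_{4e+2}\subset x^{-q}\cO^n$, the frame is $2q$-bounded.
\end{proof}

\subsection{Conclusion of the proof}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:defects}]
Statement \eqref{eq:ind} holds for $e=0$ by definition. Suppose that it holds for $e$. If $e\notin\cE$, we apply Proposition \ref{prop:regular}(1). If $e\in\cE$, we apply Propositions \ref{prop:first} and \ref{prop:second}. In both cases stages $4e+1$ and $4e+2$ are as claimed, and $\Lambda_{4e+3}$ is saturated with reduction of type $\Theta_eh_2$. Proposition \ref{prop:regular}(2) then deals with the next two stages and gives \eqref{eq:ind} for $e+1$.
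\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
We apply Theorem \ref{thm:stages} to Construction \ref{const:frames}, with $m=2q$. The polynomial $f=\prod(y-x^{2q}z_i)$ has coefficients in the finite field $\FF_0$. We have $Q_{4e+1}=q_1Q^e$ and $Q_{4e+2}=q_1qQ^e$. So Theorem \ref{thm:defects} gives
\[ \ehk(\fa)=r_0+\frac{Q-1}{q_1^2}\Big(1-\frac2q\Big)\sum_{e\in\cE}Q^{-2e} \]
with $r_0\in\QQ$. The coefficient of the sum is positive because $q>2$.
\end{proof}

\section{Transcendence and applications}\label{sec:app}

We use the following case of Ridout's theorem \cite{Ridout}. Let $\vartheta$ be a real algebraic number, let $Q\geq2$ be an integer and let $\epsilon>0$. Then there are only finitely many pairs of integers $(a,i)$ with $i\geq0$ and $0<|\vartheta-aQ^{-i}|<Q^{-(1+\epsilon)i}$.

\begin{proof}[Proof of Theorem \ref{main1}]
For (1), it suffices by Theorem \ref{main2} to show that $\vartheta=\sum_{e\in\cE}Q^{-2e}$ is transcendental. The set $\cE$ is infinite, since it contains $j_0(p^i-1)/2$ whenever $p^i\equiv1$ modulo $N$. If $e<e'$ both lie in $\cE$, then $j_0+2e'\geq2(j_0+2e)$, so $e'\geq2e$. Thus the partial sum ending at $e$ has the form $aQ^{-2e}$ with
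\[ 0<\vartheta-aQ^{-2e}\leq2Q^{-4e}. \]
By Ridout's theorem, $\vartheta$ is not algebraic.

For (2), we pass to a subring whose maximal ideal is $\fa$. This standard device is a case of the formula for finite extensions in \cite{WY}, which is also used in \cite{Abelian}. Let $S=k+\fa\subset R$. The ring $R$ is finite over the complete $k$-subalgebra generated by a set of generators of $\fa$, and $S$ contains this subalgebra. So $S$ is a two-dimensional complete Noetherian local domain, with maximal ideal $\mathfrak n=\fa$. The $S$-module $R/S$ has finite length, and the Frobenius powers of $\mathfrak n$ have boundedly many generators. Tensoring $0\to S\to R\to R/S\to0$ with $S/\mathfrak n^{[p^i]}$ therefore shows that $\ell(S/\mathfrak n^{[p^i]})-\ell(R/\fa^{[p^i]})$ is bounded. Hence $\ehk(S)=\ehk(\fa)$.
\end{proof}

Adjoining power series variables does not change the multiplicity. Combined with integrality in dimension at most one, this gives the following.

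\begin{cor}
A complete local $k$-algebra of dimension $i$ with residue field $k$ and irrational Hilbert--Kunz multiplicity exists if and only if $i\geq2$. For each $i\geq2$ there is such a domain whose multiplicity is transcendental.
\end{cor}

\begin{cor}
For $R$ and $\fa$ as in Theorem \ref{main2}, the Hilbert--Kunz series
\[ \mathcal H(T)=\sum_{i\geq0}\ell(R/\fa^{[p^i]})\,T^i \]
is not algebraic over $\QQ(T)$.
\end{cor}
\begin{proof}
As $T$ increases to $p^{-2}$, the function $(1-p^2T)\mathcal H(T)$ tends to $\ehk(\fa)$. A finite limit of an algebraic function over $\QQ$ at a rational point is an algebraic number.
\end{proof}

Recall from \cite{MT1} that a function $\varphi:[0,1]\cap\mathbb Z[1/p]\to\QQ$ is a \emph{$p$-fractal} if the functions $\tau\mapsto\varphi((\tau+b)/p^i)$, for $i\geq0$ and $0\leq b<p^i$, span a finite-dimensional $\QQ$-vector space. It is proved there that over a finite field the function
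\[ \varphi_{J,f}(a/p^i)=p^{-2i}\,\ell\big(A/(J^{[p^i]},f^a)\big) \]
is a $p$-fractal, for $f$ reduced and $J$ of finite colength.

\begin{cor}
For the polynomial $f$ and the ideal $J\subset k[[x,y]]$ constructed above, $\varphi_{J,f}$ is not a $p$-fractal.
\end{cor}
\begin{proof}
Let $\tau_e$ be the $e$th iterate of $0$ under $\tau\mapsto(\tau+c)/Q$. If $\varphi_{J,f}$ were a $p$-fractal, then the rational numbers $\varphi_{J,f}(\tau_e)$ would satisfy a linear recurrence over $\QQ$. Their limit would then be rational. But $\tau_e=n'_{4e}/Q_{4e}$ in the notation of Proposition \ref{prop:series}, so this limit is $\ehk(\fa)/d$.
\end{proof}

\begin{rmk}
The domain $S$ in Theorem \ref{main1}(2) is not normal. Our argument does not decide whether the maximal ideal of a normal surface singularity can have irrational Hilbert--Kunz multiplicity.
\end{rmk}

\end{document}
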